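# Piecewise linear asymptotics of Kähler–Einstein currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a projective variety with log terminal singularities, carrying a Kähler–Einstein current $\omega$. We determine the size of $\omega$ near $X_{\rm sing}$ up to subpolynomial factors, with no further assumption on the singularities. On suitable log resolutions, the logarithms of the Kähler–Einstein distance, of the metric tensor and of the curvature radius are asymptotic to piecewise linear functions of the logarithms of the coordinates. The slopes are algebraic numbers, obtained from $X$ alone by repeatedly minimizing normalized volumes. For toroidal singularities this gives a closed formula for $\omega$.

## Introduction

### The main problem

Let $X$ be a normal projective variety with klt singularities. A Kähler–Einstein current on $X$ is a closed positive current $\omega$ with bounded local potentials, which is a Kähler metric with $\operatorname{Ric}\omega=\lambda\omega$ on $X_{\rm reg}$. These currents are constructed by pluripotential methods [EGZ09, BBEGZ19], which say little about the metric near $X_{\rm sing}$.

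Guedj, Guenancia and Zeriahi [GGZ23] single out the asymptotic behaviour near $X_{\rm sing}$ as a major open problem. They study its first instance, whether $\omega$ dominates a Kähler form $\omega_X$, and show that the opposite domination fails on every singular variety. This leaves the following question.

**Main Question.** *How fast does $\omega$ blow up, at each point near $X_{\rm sing}$ and in each direction? Is the answer given by algebraic geometry?*

**Known cases.**

- *Polynomial bounds.* The inequality $\omega\ge c\,\omega_X$ is proved in [GGZ23] for smoothable singularities and for threefolds, under curvature sign conditions, and in [CCHSTT] in general. Building on [Sz24], Guo, Song and Sturm [GSS26] show that the metric completion is an RCD space, bi-Hölder homeomorphic to $X$. The exponents in these estimates are not identified.
- *Special singularities.* Precise models are known at quotient singularities [LT19], at certain cone singularities [HS17, CS23], and at $A_k$ singularities [CS23].
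- *Tangent cones.* By [DS17, LX18, LWX21], the tangent cone at a fixed point $x$ is governed by the valuation minimizing Li's normalized volume.

The tangent cone at $x$ describes $\omega$ at a nearby point $y$ only if $y$ stays away from the singular rays of the cone. Such rays may exist even when $x$ is an isolated singularity. Near them one has to rescale again around $y$, possibly several times, at scales depending on $y$. For one-parameter degenerations, algebraic descriptions of such repeated bubbling were proposed by Sun [Sun23], de Borbon and Spotti [dBS23], and Odaka [Oda24]. In the Main Question $y$ ranges over all of $X$, and one must show that finitely many algebraic data account for every way of approaching $X_{\rm sing}$.

### Statement of the results

We assume that $\omega$ lies in the class of an ample line bundle, and write $d$ for its distance function.

A continuous function $\Phi$ on $\mathbb R_{\ge0}^k$ is called *piecewise linear* if the orthant is a finite union of polyhedral cones on which $\Phi$ is linear, and all coefficients involved are real algebraic numbers.

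Let $W$ be a projective variety, $Z\subsetneq W$ a closed subset, and $\rho$ the norm of a system of generators of its ideal. Let $u$ be a real function on a dense Zariski open set $W^\circ$. We say that $u$ is *piecewise linear along $Z$* if there is a resolution $\pi:W'\to W$, with a simple normal crossing divisor $E$ containing the preimages of $Z$ and $W\setminus W^\circ$, such that the following holds. Near each point of $W'$, in coordinates where $E=\{s_1\cdots s_k=0\}$, there is a piecewise linear $\Phi$ with
$$u\circ\pi=\Phi(-\log|s_1|,\dots,-\log|s_k|)+o(\log\rho)$$
as $\rho\to0$, uniformly off $E$.

**Theorem A.** *The function $\log d$ on $X\times X$ is piecewise linear along the diagonal. The resolution and the functions $\Phi$ can be chosen independently of $\omega$.*

Thus a single algebraic model computes $d(y,z)$ up to a factor $d(y,z)^{o(1)}$, simultaneously for all pairs of nearby points.

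The metric tensor behaves in the same way. For $y\in X_{\rm reg}$, let $r_\omega(y)$ be the supremum of the $r\le1$ such that $B(y,r)\subset X_{\rm reg}$ and $|\mathrm{Rm}|\le r^{-2}$ on $B(y,r)$.

**Theorem B.** *On the closure of $\mathbb P(TX_{\rm reg})$, the function $\log(|v|_\omega/|v|_{\omega_X})$ is piecewise linear along the preimage of $X_{\rm sing}$. On $X$, the function $\log r_\omega$ is piecewise linear along $X_{\rm sing}$. In both cases the models can be chosen independently of $\omega$.*

In particular, the optimal Hölder exponent of $d$ and the optimal blow-up exponents of $\omega$ and $r_\omega^{-1}$ are algebraic numbers depending only on $X$ (Corollary 5.2).

The functions $\Phi$ can be computed. Let $\sigma$ be an $n$-dimensional $\mathbb Q$-Gorenstein cone, with toric variety $U_\sigma$ and character lattice $M$. Every nonzero face $\tau$ defines a toric singularity of dimension $\dim\tau$. Let $\xi_\tau\in\tau$ be its volume-minimizing Reeb vector [MSY06], normalized to have log discrepancy $\dim\tau$. Given a complete flag of faces $\sigma=\tau_1\supset\dots\supset\tau_n\supset\tau_{n+1}=0$, choose $m_l\in M$ orthogonal to $\tau_{l+1}$ but not to $\tau_l$.

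**Theorem C.** *Let $\phi:U\to U_\sigma$ be an étale map from a Zariski open subset of $X$. Let $y$ vary in a compact subset of $U$, with $\phi(y)$ in the torus, and write $u=-\log|\phi(y)|=\sum c_l\,\xi_{\tau_l}$. In the region where the $c_l$ are bounded below, as $|u|\to\infty$,*
$$\omega=e^{o(|u|)}\sum_{l=1}^n e^{-2(c_1+\dots+c_l)}\; i\,\frac{d\chi^{m_l}\wedge d\bar\chi^{m_l}}{|\chi^{m_l}|^2},$$
*in the sense of two-sided inequalities between Hermitian forms.*

As the flag varies these regions cover the compact set, apart from the toric boundary. The singularities need not be isolated, and the $\xi_\tau$ may be irrational.

The proofs have three steps.

*Step 1.* Polynomials of one fixed degree give faithful coordinates on every Kähler–Einstein ball, whatever its centre and radius. This uses the three circles argument of Donaldson and Sun, and the boundedness theorem of Xu and Zhuang.

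*Step 2.* A sequence $y_i\in X$ is a point of $X$ over a valued field, and the balls $B(y_i,\rho_i^a)$ define a path of models of $X$, indexed by $a\ge0$. At every time, this path moves in the direction of the valuation minimizing the normalized volume of the current special fibre. This rule is close to the algorithms of [dBS23, Oda24]. We show that it determines the path.

*Step 3.* By Step 1 the paths have bounded complexity, so the rule is a first-order formula in an algebraically closed valued field. Quantifier elimination then produces finitely many linear pieces. The use of definability to obtain piecewise linearity is in the spirit of [HL16].

We obtain no rate for the error term. In particular the models are not claimed to be bi-Lipschitz to $\omega$.

### Contents

Section 1 collects facts on blow-up limits. Step 1 is carried out in Section 2. Section 3 is algebraic and treats the paths of Step 2, which are identified with the metric in Section 4. Theorems A and B are proved in Section 5, and Theorem C in Section 6.

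## 1. Blow-up limits

### 1.1. Kähler–Einstein currents

**Setup 1.1.** Let $(X,\omega)$ be as above, of dimension $n\ge2$. Let $\delta$ be the norm of a system of generators of the ideal of $X_{\rm sing}$. We cover $X$ by the interiors of finitely many compact sets $U_0$, each contained in an affine Zariski open set $U\subset\mathbb C^N$ on which $mK_X$ is trivial. We work with one such pair at a time. Fix a small power $r_0$ of $1/2$ such that $B(y,4r_0)\Subset U$ for $y\in U_0$. Radii are at most $r_0$, and are called *dyadic* if they are powers of $1/2$.

Let $\theta(y,r)$ be the volume of $B(y,r)$ divided by that of the ball in the comparison space form. For $f$ holomorphic on $B(y,r)$, let $\|f\|_r^2$ be the mean of $|f|^2$ on this ball. The *frequency* of $f$ is
$$\mathcal N(f,r)=\log_2\big(\|f\|_r/\|f\|_{r/2}\big).$$

**Theorem 1.2.**

1. [GSS26] *The completion of $(X_{\rm reg},\omega)$ is a non-collapsed $\mathrm{RCD}(\lambda,2n)$ space homeomorphic to $X$.*
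2. [CCHSTT] *One has $\omega\ge c\,\omega_X$.*
3. [Sz24, §3; GSS26] *There is $\varepsilon>0$ such that $B(y,r/2)\subset X_{\rm reg}$ whenever $r\le\varepsilon$ and $\theta(y,r)\ge1-\varepsilon$. No sequence of rescalings of $X$ converges to the product of $\mathbb R^{2n-2}$ and a two-dimensional cone of angle less than $2\pi$.*

Hence $\theta(y,r)$ is non-increasing in $r$ and bounded below by some $\kappa>0$. Holomorphic functions are harmonic on this RCD space, so
$$\sup_{B(y,r/2)}\big(|f|+r|df|\big)\le C\|f\|_r.\tag{1.1}$$
The Monge–Ampère equation gives $\omega^n\le C\delta^{-C}\omega_X^n$. Together with (2), this yields
$$c\,\omega_X\le\omega\le C\delta^{-C}\omega_X.\tag{1.2}$$

### 1.2. Semistable cones

Let $Y$ be an affine variety whose ring has a real grading $\bigoplus_{\mu\ge0}R_\mu$, with $R_0$ the ground field. The grading defines a torus action with Reeb vector $\xi$, and a valuation at the vertex. We call $(Y,\xi)$ a *semistable cone* if $Y$ is klt, this valuation has log discrepancy $A(\xi)=n$, and it minimizes the normalized volume $A^n\cdot\operatorname{vol}$. The minimum is the *local volume* of the vertex. By [LX18], these are the K-semistable Fano cones, with normalized Reeb vector.

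**Theorem 1.3.**

1. [XZ21, LX18] *At a klt point, the minimizer of the normalized volume is unique up to scaling. A quasi-monomial valuation whose graded ring is that of a K-semistable Fano cone is a minimizer.*
2. [Xu20, BL21] *In a $\mathbb Q$-Gorenstein family of klt singularities, the local volume is constructible and lower semicontinuous.*
3. [XZ24] *Semistable cones of dimension $n$ with $\operatorname{vol}(\xi)\ge\kappa$ form, together with their torus actions, a bounded family.*

In a family as in (3), $\xi$ is the unique minimizer of a rational function with rational coefficients. These cones therefore have finitely many Hilbert functions, all their degrees are algebraic numbers, and their rings are generated in degrees at most some $b_*$.

### 1.3. Donaldson–Sun theory

We fix a non-principal ultrafilter on $\mathbb N$. Limits are taken along it, statements about sequences are meant for almost all indices, and we usually omit the index. A *scale* is a sequence of radii. We write $r\ll r'$ if $r/r'\to0$, $r\lesssim r'$ if this ratio is bounded, and $r\asymp r'$ if $r\lesssim r'\lesssim r$.

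Given a sequence $y$ in $U_0$ and a scale $r\to0$, let $(Z_r,p)$ be the pointed limit of $(X,r^{-1}d,y)$. We call it a *blow-up limit*. Tangent cones of blow-up limits, at points or at infinity, are again blow-up limits.

**Theorem 1.4** (Donaldson–Sun). *Let $(Z,p)$ be a blow-up limit.*

1. *$Z$ is a normal affine variety, whose ring $R(Z)$ consists of the holomorphic functions of polynomial growth. The convergence is smooth on $Z_{\rm reg}$. Locally bounded sequences of holomorphic functions converge to holomorphic functions.*
2. *If $Z$ is a metric cone with vertex $p$, homogeneity makes it a semistable cone, and $\operatorname{vol}(\xi)$ is its volume density. A holomorphic function on a ball about $p$ is the orthogonal sum of its homogeneous components. On any ball, a homogeneous function is a limit of holomorphic functions on the corresponding balls of $X$.*
3. *A nonzero germ $g$ at $p$ has finite order $\operatorname{ord}g=\lim_{s\to0}\log\|g\|_s/\log s$. The graded ring of $\operatorname{ord}$ degenerates flatly and equivariantly to the ring of the tangent cone at $p$. This also holds for $Z=X$. Likewise, the graded ring of $R(Z)$ for the order of growth degenerates to the ring of the tangent cone at infinity.*

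These results are proved in [DS17, §§2–3] for limits of manifolds. Smoothness of the approximating spaces enters there through four facts, all of which hold for $X$.

- Volume convergence, volume cone rigidity and the stratification hold for non-collapsed RCD spaces [DG16, DG18].
- The convergence is smooth outside a closed set of dimension less than $2n-2$. Indeed, Theorem 1.2(3) and [And90] give smooth convergence where the density is close to 1. The limit has no boundary [BNS22] and no codimension two cones, so the remaining set has dimension at most $2n-3$.
- Holomorphic sections satisfy uniform sup and gradient estimates [Sz24, §3].
- Hörmander's estimate holds on $X_{\rm reg}$ and on the regular part of a Stein open set, since these carry complete Kähler metrics [Dem82]. The resulting holomorphic sections extend by normality.

With these substitutions, which are also those made in [Sz24, GSS26], the proofs apply unchanged. A rescaled trivialization of $mK_U$ converges to a trivialization of $mK_Z$ with locally finite volume, so $Z$ is klt. For the semistability of Ricci-flat cones and the volume formula, see [LX18] and [HS17, Appendix C].

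Let $\Theta$ be the set of densities of the blow-up limits that are cones, and $\Sigma$ the set of their degrees. By Theorem 1.3, $\Theta$ is finite and $\Sigma$ is a discrete set of algebraic numbers. By (1.1), positive degrees are at least 1.

Let $R_{\le b}(Z)$ denote the functions of growth order at most $b$. By (3), the dimensions of $\mathcal O_{Z,p}/\{\operatorname{ord}>b\}$ and of $R_{\le b}(Z)$ equal that of $R_{\le b}$ for the relevant tangent cone. Moreover, $R_{\le b}(Z)$ generates $R(Z)$ when $b\ge b_*$.

### 1.4. Three circles

Fix a sequence $y$. The densities of $Z_r$ at $p$ and at infinity belong to $\Theta$. If they agree, $Z_r$ is a cone. Otherwise they bound an open interval, and the intervals attached to scales $r\ll r'$ are disjoint. So there are dyadic scales
$$r_0=r^{(0)}\gg r^{(1)}\gg\dots\gg r^{(q)},\qquad q\le|\Theta|,$$
such that $Z_r$ is a cone whenever $r$ is comparable to none of them. We put $r^{(q+1)}=0$.

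For $b>0$ outside $\Sigma$, let $h_b(y,r)$ be the largest dimension of a space of holomorphic functions on $B(y,r)$ whose nonzero elements satisfy $\mathcal N(f,r)\le b$. We call a dyadic radius $r$ *$b$-good* at $y$ if $h_b(y,r)=h_b(y,r/2)$ and
$$\mathcal N(f,r)\le b\ \Longrightarrow\ \mathcal N(f,r/2)<b$$
for every holomorphic $f\ne0$ on $B(y,r)$.

**Lemma 1.5.**

1. *If $Z_r$ is a cone, then $r$ is $b$-good and $h_b(y,r)=\dim R_{\le b}(Z_r)$.*
2. *The number of dyadic radii that are not $b$-good at a point of $U_0$ is bounded in terms of $b$.*
3. *For a given sequence $y$ and small $\varepsilon>0$, all dyadic radii in $[r^{(l+1)}/\varepsilon,\ \varepsilon r^{(l)}]$ are $b$-good.*

*Proof.* (1) Suppose that the implication fails, and normalize $\|f\|_{r/2}=1$. The limit $g$ satisfies $\|g\|_1\le2^b$, $\|g\|_{1/2}=1$ and $\|g\|_{1/4}\le2^{-b}$. Since $\|g\|_s^2=\sum c_\mu s^{2\mu}$, the equality case of Cauchy–Schwarz makes $g$ homogeneous of degree $b$. This is impossible.

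Approximating a basis of $R_{\le b}(Z_r)$ gives $h_b\ge\dim R_{\le b}(Z_r)$. A space of larger dimension would have in its limit a nonzero function with no component of degree below $b$, and this function has frequency greater than $b$. The same computation applies to $r/2$.

(2) By (1) and volume cone rigidity, there is $\eta>0$ such that $r$ is $b$-good whenever $r\le\eta^2$ and $\theta(y,\eta r)-\theta(y,r/\eta)\le\eta$. Now use the monotonicity of $\theta$.

(3) The variation of $\theta$ on this range tends to 0 with $\varepsilon$. Otherwise $\theta$ would take a fixed value outside $\Theta$ at a scale $r$ with $r^{(l)}\gg r\gg r^{(l+1)}$, and $Z_r$ would not be a cone. So the criterion in (2) applies. ∎

## 2. Uniform algebraic charts

Let $V_k\subset\mathbb C[U]$ be the space of restrictions of polynomials of degree at most $k$. Consider a sequence of subspaces of $V_k$ whose elements have bounded frequency at the dyadic multiples of $r$. By (1.1), a basis orthonormal for $\|\cdot\|_r$ converges on $Z_r$. We call the span of these limits the *limit* of the subspaces. It has the same dimension.

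### 2.1. A degree that works at all scales

**Proposition 2.1.** *There are $D$ and $N_0$ with the following properties.*

1. *$\mathcal N(f,r)\le N_0$ for all $y\in U_0$, all dyadic $r$ and all nonzero $f\in V_D$.*
2. *For every blow-up limit $Z$, the limit of $V_D$ generates $R(Z)$.*

*Proof.* Fix $b>b_*$ outside $\Sigma$ and an integer $e>b$. Set $D=e^{|\Theta|+1}$. Fix a sequence $y$. Put $Z_l=Z_{r^{(l)}}$, with $Z_0=(U,\lim y)$ and $R(Z_0)=\mathbb C[U]$. We prove by induction on $l\le q+1$ that, for all dyadic scales $r\gtrsim r^{(l)}$:

(a) for every $k$ and every sequence of nonzero $f\in V_k$, the frequency $\mathcal N(f,r)$ is bounded;

(b) the limit of $V_{e^l}$ generates $R(Z_r)$.

Both statements are clear for $l=0$. Assume them for $l$.

Let $f\in V_k$, and let $g\neq0$ be the limit of $f/\|f\|_{r^{(l)}}$ on $Z_l$. If $b'\notin\Sigma$ and $b'>\operatorname{ord}g$, then $\mathcal N(g,2^{-j})<b'$ for infinitely many $j$. By Lemma 1.5(3), there is $\varepsilon>0$ such that
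$$\mathcal N(f,r)<b'\quad\text{for all dyadic } r\in[r^{(l+1)}/\varepsilon,\ \varepsilon r^{(l)}].\tag{2.1}$$
This gives (a) for $r\gg r^{(l+1)}$. If $l<q$, it also shows that $f/\|f\|_{r^{(l+1)}/\varepsilon}$ converges to a nonzero holomorphic function on $Z_{l+1}$. That function vanishes on no ball, which gives (a) for $r\asymp r^{(l+1)}$.

We turn to (b). The limit of $V_{e^{l+1}}$ on $Z_l$ contains all polynomials of degree at most $e$ in a set of generators of $R(Z_l)$. So it surjects onto $\mathcal O_{Z_l,p}/\mathfrak m_p^e$. Holomorphic functions are Lipschitz, so elements of $\mathfrak m_p^e$ have order at least $e>b$. The limit therefore contains a complement to the ideal $\{\operatorname{ord}>b\}$. This complement has dimension $h=\dim R_{\le b}(C)$, where $C$ is the tangent cone of $Z_l$ at $p$. Lift it to a sequence of $h$-dimensional subspaces $W\subset V_{e^{l+1}}$.

Every sequence of nonzero $f\in W$ satisfies (2.1) with $b'=b$. So for $r^{(l)}\gg r\gtrsim r^{(l+1)}$, the limit of $W$ on $Z_r$ is an $h$-dimensional subspace of $R_{\le b}(Z_r)$.

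On the other hand, $h_b(y,\cdot)$ is constant on the range of Lemma 1.5(3). By a diagonal argument, both $C$ and the tangent cone at infinity of $Z_r$ are limits of balls with radii in this range. Lemma 1.5(1) and Theorem 1.4(3) then give $\dim R_{\le b}(Z_r)=h$. Hence the limit of $W$ is all of $R_{\le b}(Z_r)$, which generates $R(Z_r)$.

This completes the induction and proves (2). Since (a) holds for all sequences $(y,r,f)$, the bound in (1) is uniform. ∎

From now on $V=V_D$. Let $V_y\subset V$ be the subspace of functions vanishing at $y$, and $J=\dim V_y$. Let $F_{y,r}:U\to\mathbb C^J$ be the closed embedding given by a basis of $V_y$ orthonormal for $\|\cdot\|_r$.

**Corollary 2.2.** *For $y\in U_0$ and $z\in U$,*
$$1+|F_{y,r}(z)|\ge c\,\frac{d(y,z)}r .$$
*If $d(y,z)\le r_0/2$, then $|F_{y,r}(z)|\le C\,(1+d(y,z)/r)^{N_0}$.*

*Proof.* The upper bound follows from (1.1) and Proposition 2.1(1).

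For the lower bound we may assume $s=d(y,z)\ge r$. If $s$ is bounded below, use the coordinates of $\mathbb C^N$ centred at $y$, whose norms $\|\cdot\|_r$ are $O(r)$.

For small $s$ we have $|F_{y,s}(z)|\ge c$. Otherwise the limit of $V_y$ on some $Z_s$ would vanish at a point other than $p$, contradicting Proposition 2.1(2). Finally, (1.1) gives $\|f\|_r\le C(r/s)\|f\|_s$ for $f\in V_y$, and the bound follows. ∎

The closures of the varieties $F_{y,r}(U)$ in $\mathbb P^J$ lie in one orbit of the affine group in a Hilbert scheme $\mathcal H$. By the *affine part* of a point of $\mathcal H$ we mean the intersection of the corresponding subscheme with $\mathbb A^J$.

**Lemma 2.3.** *Let $r\to0$, and let $F:Z_r\to\mathbb C^J$ be the limit of $F_{y,r}$. The affine part of the limit of $F_{y,r}(U)$ in $\mathcal H$ is the reduced variety $F(Z_r)\simeq Z_r$.*

*Proof.* By Proposition 2.1, $F$ is a closed embedding. By Corollary 2.2, points with bounded image stay at distance $O(r)$ from $y$. So the affine part is supported on $F(Z_r)$.

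Let $x$ be a regular point of $Z_r$. Points whose image is close to $F(x)$ are close to $x$, and there $F_{y,r}$ converges smoothly to an embedding. So the limit cycle has multiplicity one.

A point of the orbit closure is the special fibre of a flat family over a smooth curve with general fibre in the orbit. Here the affine part of the special fibre is generically reduced, with normal irreducible support. It is reduced by Hironaka's lemma [Har77, III.9.12]. ∎

### 2.2. Splitting by frequency

Let $\mu_1<\mu_2<\cdots$ be the positive elements of $\Sigma$. Choose $b_j\in(\mu_j,\mu_{j+1})$, and put $b_0=-\infty$. We use only the finitely many indices up to the first one with $b_j\ge N_0$.

**Lemma 2.4.** *There is $L$ such that, for any $y\in U_0$ and $r_{\min}>0$, the dyadic radii in $[r_{\min},r_0]$ can be divided into at most $L$ intervals $I$ with the following property. There is a decomposition $V_y=\bigoplus_jV^j$, depending on $I$, such that*
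$$b_{j-1}<\mathcal N(f,r)\le b_j\qquad\text{for all } f\in V^j\setminus0,\ r\in I.$$

*Proof.* Diagonalize $\|\cdot\|_r$ and $\|\cdot\|_{r/2}$ simultaneously on $V_y$. Let $V_j^-(r)$ be the span of the basis vectors of frequency at most $b_j$, and $V_j^+(r)$ the span of the others. If $r$ is $b_j$-good, the min-max principle gives $\dim V_j^-(r/2)\ge\dim V_j^-(r)$.

By Lemma 1.5(2), we can therefore divide the radii into boundedly many intervals $I=[r',r'']$ of two kinds: single radii, and intervals on which all radii are good for all $b_j$ and all these dimensions are constant.

Nonzero elements of $V_j^-(r'')$ have frequency at most $b_j$ throughout $I$. Nonzero elements of $V_j^+(r')$ have frequency greater than $b_j$ throughout $I$. These two spaces are thus complementary, and the two flags are opposite. Take $V^j=V_j^-(r'')\cap V_{j-1}^+(r')$, with $V_0^+=V_y$. ∎

## 3. Semistable paths

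This section does not involve the metric.

### 3.1. Models

Let $K\supset\mathbb C$ be a complete algebraically closed field, with a valuation $\operatorname{val}:K\to\mathbb R\cup\{\infty\}$ trivial on $\mathbb C$. Assume given a homomorphism $a\mapsto t^a$ from $\mathbb R$ to $K^*$ with $\operatorname{val}t^a=a$. Let $K^\circ$ be the valuation ring and $k$ the residue field.

Let $f=(f_j)$ be a finite set of generators of $K[U]$, with ideal of relations $\mathfrak I$. For real weights $\alpha=(\alpha_j)$, put
$$\mathcal A(f,\alpha)=K^\circ[t^{-\alpha_j}f_j],\qquad \mathcal B=\{z\in U(K):\operatorname{val}f_j(z)\ge\alpha_j\ \forall j\},\qquad Y=\operatorname{Spec}\mathcal A\otimes k.$$
The scheme $Y$ is empty or of pure dimension $n$, and is defined by the initial ideal $\operatorname{in}_\alpha\mathfrak I$. Initial forms consist of the terms of lowest weight.

We use two facts on Gröbner complexes [MS15, §§2.4–2.5], applied to the homogenization of $\mathfrak I$. The ideal $\operatorname{in}_{\alpha+a\xi}\mathfrak I$ changes at only finitely many $a\in\mathbb R$. Moreover,
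$$\operatorname{in}_{\alpha+\varepsilon\xi}\mathfrak I=\operatorname{in}_\xi(\operatorname{in}_\alpha\mathfrak I)\quad\text{for small }\varepsilon>0.\tag{3.1}$$

**Lemma 3.1.** *Assume that $Y$ is integral. Then $\nu(g)=\min_{z\in\mathcal B}\operatorname{val}g(z)$ is a valuation on $K[U]$, and $\mathcal A=\{\nu\ge0\}$. The bundle $mK_Y$ is trivial on $Y_{\rm reg}$.*

*Proof.* The completion of $\mathcal A$ is a formal model of the affinoid domain $\mathcal B$, with reduced special fibre. It is therefore the unit ball for the supremum norm, and this norm is multiplicative because $Y$ is integral [BGR84, §§6.2.3, 6.4.3]. This gives the first assertion.

Let $\Omega$ trivialize $mK_U$. Cover $Y_{\rm reg}$ by principal open subsets of $\operatorname{Spec}\mathcal A$ that are smooth over $K^\circ$ and have trivial relative canonical bundle. On each of them, $\Omega$ is the product of a generator and a function $g$ invertible on the generic fibre. The number $c=\nu(g)$ does not depend on the open set. By the first assertion, applied to the open set, $t^{-c}g$ is a unit there. So $t^{-c}\Omega$ reduces to a trivialization on $Y_{\rm reg}$. ∎

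**Lemma 3.2.** *Let $\mathcal Y\subset\mathbb A^J\times S$ be flat over a variety $S$ and contain $\{0\}\times S$. Assume that a closed fibre $Y_s$ is a klt variety. Assume also that the geometric generic fibre $Y_\eta$ is integral, with $mK$ trivial on its regular locus. Then $Y_\eta$ is klt at $0$.*

*If moreover $\mathcal Y$ is invariant under the torus generated by a positive vector $\xi$, and $(Y_s,\xi)$ is a semistable cone, then so is $(Y_\eta,\xi)$, with the same Hilbert function.*

*Proof.* Normality, the Cartier property of $mK$, the klt property and the local volume are constructible. After a generically finite base change and restriction to a general curve through $s$, we may assume that $S$ is a smooth curve. We may also assume that $mK_{\mathcal Y/S}$ has a trivialization $\Omega$ on the relative smooth locus over $S\setminus\{s\}$.

The total space is normal along $Y_s$. There the divisor of $\Omega$ is a multiple of the principal divisor $Y_s$. So $mK_{\mathcal Y}$ is Cartier near $Y_s$, and inversion of adjunction [KM98, Theorem 5.50] shows that the nearby fibres are klt at $0$.

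In the equivariant case, flatness keeps the Hilbert function constant. The weight of a local generator of $mK_{\mathcal Y/S}$ at the vertex is also constant. So $A(\xi)=n$ on $Y_\eta$, and the normalized volume of $\xi$ is the local volume of $Y_s$. By lower semicontinuity, this is at most the local volume of $Y_\eta$. Thus $\xi$ is a minimizer on $Y_\eta$. ∎

### 3.2. Uniqueness

**Definition 3.3.** Let $y\in U(K^\circ)$. A *semistable path* at $y$ is a family $(\mathcal A_a)_{a\ge0}$ of subalgebras of $K[U]$, with $\mathcal A_0=K^\circ[U]$, satisfying the following condition. The half-line is a finite union of closed intervals, on each of which $\mathcal A_a=\mathcal A(f,\alpha+a\xi)$, where:

- the generators $f_j$ vanish at $y$, and the slopes $\xi_j$ are positive;
- for all but finitely many $a$, the special fibre $Y_a$ is invariant under the torus generated by $\xi$, and $(Y_a,\xi)$ is a semistable cone.

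We write $\mathcal B_a$ for the associated sets. The reduction of $y$ is the *origin* of $Y_a$.

**Proposition 3.4.** *Along a semistable path, every $Y_a$ is integral and is klt at the origin. Let $\nu_a$ be the valuation given by Lemma 3.1. There is a minimizer $w_a$ of the normalized volume at the origin of $Y_a$, with graded ring $k[Y_{a+\varepsilon}]$, such that*
$$\nu_{a+\varepsilon}(g)=\varepsilon\,w_a(\bar g)\tag{3.2}$$
*for every $g\in\mathcal A_a$ with reduction $\bar g\ne0$ and all $\varepsilon>0$ small enough in terms of $g$.*

*Proof.* We have $Y_0=U_k$. For $a>0$, use the generators of the interval to the left of $a$. By (3.1) for $-\xi$, the degree filtration of $k[Y_a]$ has graded ring $k[Y_{a-\varepsilon}]$, which is a domain. So $Y_a$ is integral.

Now use the generators of the interval to the right of $a$. For $\bar g\in k[Y_a]$, let $w_a(\bar g)$ be the largest $\xi$-order of a polynomial representing $\bar g$. It is finite for $\bar g\neq0$, by Krull's intersection theorem. By (3.1), the graded ring of $w_a$ is $k[Y_{a+\varepsilon}]$. Hence $w_a$ is a valuation centred at the origin. It is quasi-monomial, since its graded ring is finitely generated of dimension $n$.

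A rational vector close to $\xi$, in the Lie algebra of the torus generated by $\xi$, gives the same initial ideal. It defines a flat degeneration of $Y_a$ to $Y_{a+\varepsilon}$ over $\mathbb A^1$. By Lemmas 3.1 and 3.2, $Y_a$ is klt at the origin. By Theorem 1.3(1), $w_a$ is a minimizer.

To prove (3.2), represent $g$ by a polynomial over $K^\circ$ in the generators of $\mathcal A_a$. After subtracting a relation, we may assume that its reduction $G$ has $\xi$-order $w_a(\bar g)$. Then $\operatorname{in}_\xi G$ does not vanish on $Y_{a+\varepsilon}$. For small $\varepsilon$, the element $t^{-\varepsilon w_a(\bar g)}g$ lies in $\mathcal A_{a+\varepsilon}$ and reduces to $\operatorname{in}_\xi G$. ∎

**Proposition 3.5.** *There is at most one semistable path at $y$.*

*Proof.* Take two paths. By Lemma 3.1, $\mathcal B_a$ and $\mathcal A_a$ determine each other. For $a>0$ we have $\mathcal B_a=\bigcap_{a'<a}\mathcal B_{a'}$. So it suffices to show that paths agreeing at $a$ agree slightly after $a$.

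The valuations $w_a$ and $w'_a$ are minimizers at the same klt point, so $w'_a=c\,w_a$. Their graded rings are then isomorphic, with Reeb vectors $\xi'=c\,\xi$. Both have log discrepancy $n$, so $c=1$.

By (3.2), for small $\varepsilon$ the valuations $\nu_{a+\varepsilon}$ and $\nu'_{a+\varepsilon}$ agree on the finitely many generators used by the two paths. Each of the algebras $\mathcal A_{a+\varepsilon}$ and $\mathcal A'_{a+\varepsilon}$ therefore contains the generators of the other. ∎

When the path exists, it defines three invariants. For $z\in U(K^\circ)$ and a tangent vector $v$ at $y$, put
$$\mathsf d(y,z)=\sup\{a:z\in\mathcal B_a\},\qquad \mathsf r(y)=\inf\{a:Y_a\text{ is smooth at the origin}\},$$
$$\mathsf n(y,v)=\lim_{a\to\infty}\Big(a+\min_{g\in\mathcal A_a}\operatorname{val}dg_y(v)\Big).$$
By the Leibniz rule, the minimum can be taken over the generators of $\mathcal A_a$.

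### 3.3. Definability

We say that a semistable path has *bounded type* if:

- it has at most $L$ intervals;
- on each interval, $f$ is a basis of the space of elements of $V\otimes K$ vanishing at $y$, and the slopes lie among the finitely many $\mu_j$ of §2.2;
- the $K^\circ$-lattices spanned by the $t^{-\alpha_j-a\xi_j}f_j$ agree at common endpoints, and give the standard lattice at $a=0$.

A function of variables in $\mathbb R\cup\{\infty\}$ is *semilinear* if its graph is a finite Boolean combination of conditions $x_j=\infty$ and of linear inequalities with real algebraic coefficients.

**Proposition 3.6.** *There are $P_1,\dots,P_s\in\mathbb C[U\times U]$ and a semilinear function $G$, independent of $K$, such that*
$$\mathsf d(y,z)=G\big(\operatorname{val}P_1(y,z),\dots,\operatorname{val}P_s(y,z)\big)$$
*whenever $y$ admits a path of bounded type. The same holds for $\mathsf r(y)$ and $\mathsf n(y,v)$, with polynomials in $y$ and in $(y,v)$.*

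*Proof.* Consider the two-sorted structure formed by $K$ and its value group. We add constants for $\mathbb C$, and multiplication by real algebraic numbers on the value group.

This structure eliminates quantifiers. For the pure valued field this is [HHM06, Theorem 2.1.1]. The additional symbols concern only the value group. So one can name by new variables the valuations of the polynomials occurring in a formula, and eliminate a field quantifier in the pure language. Quantifiers over the value group are then eliminated in the theory of ordered vector spaces.

For each of the finitely many possible $\xi$, let $S_\xi\subset\mathcal H$ be the set of points whose affine part is a semistable cone for $\xi$ with $mK$ Cartier. It is constructible by Theorem 1.3(2). The Cartier condition is automatic for the $Y_a$, by Lemma 3.1.

A basis $(f_j/\tau_j)$ with $\operatorname{val}\tau_j=\alpha_j+a\xi_j$ determines, algebraically, a point of $\mathcal H(K)$. The affine part of its reduction is $Y_a$, up to a diagonal change of coordinates. The condition that this reduction lies in $S_\xi$ is first-order. So is smoothness at the origin.

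Definable subsets of the value group are finite unions of points and intervals. Hence "for all but finitely many $a$" can be expressed by saying that the exceptional set contains no interval. A path of bounded type is described by boundedly many parameters, and the conditions on lattices are first-order.

Thus "some path of bounded type at $y$ has $\mathsf d(y,z)=a$" is a first-order formula. By Proposition 3.5 it defines a function, and quantifier elimination puts this function in the required form. The other two invariants are treated in the same way. ∎

## 4. The path of metric balls

Fix a sequence $\rho_i\to0$ of positive numbers. For a complex sequence $x$, put $\operatorname{val}x=\lim\log|x_i|/\log\rho_i$. Let $K$ be the ring of sequences with $\operatorname{val}x>-\infty$, modulo those with $\operatorname{val}x=\infty$. This is Robinson's asymptotic field. It is complete and algebraically closed [LR75], and we take $t^a=(\rho_i^a)$. A bounded sequence in $U$ defines a point of $U(K^\circ)$.

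**Theorem 4.1.** *Every sequence $y$ in $U_0$ admits a semistable path of bounded type. For every bounded sequence $z$ in $U$,*
$$\operatorname{val}d(y,z)=\mathsf d(y,z).$$
*If $\operatorname{val}\delta(y)<\infty$, then $\operatorname{val}r_\omega(y)=\mathsf r(y)<\infty$, and $\operatorname{val}|v|_\omega=\mathsf n(y,v)$ for every bounded sequence $v$ of tangent vectors at $y$.*

*Proof.* **Step 1: the lattices.** By Proposition 2.1, $c\,r^{N_0}|f|\le\|f\|_r\le C|f|$ for $f\in V_y$, where $|f|$ is a fixed norm on $V$. So for a scale $r$ with $\operatorname{val}r=a$, the formula
$$\gamma_a(f)=\operatorname{val}\|f\|_r$$
defines a non-archimedean norm on the space of elements of $V\otimes K$ vanishing at $y$. By the same proposition, it does not depend on the choice of $r$ and is Lipschitz in $a$. The lattice $\{\gamma_a\ge0\}$ is spanned by the components of $F_{y,r}$. Let $\mathcal A_a$ be the $K^\circ$-algebra generated by this lattice. Then $\mathcal A_0=K^\circ[U]$.

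**Step 2: the path is piecewise monomial.** Apply Lemma 2.4 with $r_{\min}=(\rho_i^{\,i})$. Taking valuations of radii divides $[0,\infty)$ into at most $L$ closed intervals. Fix one of positive length, with its decomposition $V_y=\bigoplus V^j$.

Let $a$ be an interior point, different from all the $\operatorname{val}r^{(l)}$. For any scale $r$ of valuation $a$, the limit $Z_r$ is a cone. A nonzero function in the limit of $V^j$ vanishes at the vertex and has frequency in $[b_{j-1},b_j]$ at every dyadic radius. It is therefore homogeneous of degree $\mu_j$.

Two conclusions follow. First, the $V^j$ are asymptotically orthogonal for $\|\cdot\|_r$. Second, $\mathcal N(f,r)\to\mu_j$ for $f\in V^j$. The latter convergence is uniform on any range $[\rho^{a'},\rho^{a}]$ such that $[a,a']$ consists of points as above, since it holds for every sequence of dyadic radii in that range.

Summing the frequencies over the range, we get, for $f^j\in V^j$,
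$$\gamma_{a'}(f^j)=\gamma_a(f^j)+\mu_j(a'-a),\qquad\gamma_a\Big(\sum_jf^j\Big)=\min_j\gamma_a(f^j).$$
By continuity these identities hold on the whole closed interval. Choose in each $V^j$ a basis orthonormal at one scale. Their union $f$ satisfies $\mathcal A_a=\mathcal A(f,\alpha+a\xi)$, with slope $\mu_j$ on $V^j$.

**Step 3: the special fibres.** Call $a$ *generic* if it is as in Step 2 and the initial ideal is constant near $a$. This excludes finitely many values. For generic $a$, (3.1) shows that $Y_a$ is invariant under the torus generated by $\xi$.

Put $r=\rho^a$, and use in each $V^j$ a basis orthonormal for $\|\cdot\|_r$. This changes the coordinates of $Y_a$ by a matrix commuting with the torus. The resulting embeddings of $U$ give a sequence $h_i\in\mathcal H(\mathbb C)$. They differ from embeddings $F_{y,r}$ by matrices tending to the identity. By Lemma 2.3, the affine part of $h_\infty=\lim h_i$ is the cone $Z_r$, graded by $\xi$.

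The same sequence defines a point of $\mathcal H(K)$. Its reduction $\bar h\in\mathcal H(k)$ has affine part $Y_a$. Suppose that a homogeneous polynomial over $\mathbb C$ vanishes at $\bar h$. Its values at the normalized coordinates of $h_i$ have positive valuation, so it vanishes at $h_\infty$. Thus $h_\infty$ lies in the Zariski closure $S$, taken over $\mathbb C$, of $\bar h$.

Consider the affine part of the universal family over $S$. It is flat and torus invariant. Its geometric generic fibre is $Y_a$, up to a field extension, and it has $Z_r$ as a closed fibre. By openness of normality, $Y_a$ is normal at the origin. Being a cone, it is normal and connected, hence integral. Lemmas 3.1 and 3.2 show that $(Y_a,\xi)$ is a semistable cone, with the same Hilbert function as $Z_r$.

So $(\mathcal A_a)$ is a semistable path of bounded type.

**Step 4: the distance.** For $a>0$, we have $z\in\mathcal B_a$ if and only if $\operatorname{val}|F_{y,\rho^a}(z)|\ge0$. By Corollary 2.2, this is equivalent to $\operatorname{val}d(y,z)\ge a$.

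**Step 5: the last interval.** Assume that $\operatorname{val}\delta(y)<\infty$, and consider the decomposition on the unbounded interval. Note that $\mu_1=1$, since $\mathbb C^n$ is a blow-up limit. We claim that $\dim V^1\ge n$.

Otherwise there are tangent vectors $v$ at $y$, of Euclidean length one, with $df(v)=0$ for all $f\in V^1$. For $f\in V^j$ with $j>1$, (1.1) and (1.2) give
$$\operatorname{val}df(v)\ge\gamma_a(f)-a-C\operatorname{val}\delta(y).$$
The right side tends to infinity with $a$, because $\mu_j>1$. So $df(v)=0$ in $K$ for every $f\in V\otimes K$. This is absurd, as $V$ contains the coordinates.

For large generic $a$ and $r=\rho^a$, the cone $Z_r$ thus carries $2n$ independent real harmonic functions of degree one. By Obata rigidity [Ket15] it is $\mathbb C^n$. By Theorem 1.2(3), the convergence is smooth near $y$. The limit of $V_y$ contains the linear functions, so
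$$|v|_\omega\asymp r\,|dF_{y,r}(v)|.$$
Taking valuations gives $\operatorname{val}|v|_\omega=\mathsf n(y,v)$.

**Step 6: the curvature radius.** Let $a$ be generic. If $Y_a$ is smooth, its local volume is $n^n$, so $Z_{\rho^a}$ has density one and is $\mathbb C^n$. Conversely, if $Z_{\rho^a}=\mathbb C^n$, then $Y_a$ is smooth, by openness of smoothness in the family of Step 3.

If $Z_{\rho^a}=\mathbb C^n$, then $r_\omega(y)\ge\rho^a$ by smooth convergence. If $\operatorname{val}r_\omega(y)<a$, then $Z_{\rho^a}$ is a smooth flat cone, hence $\mathbb C^n$. So $\operatorname{val}r_\omega(y)$ is the infimum of the generic $a$ with $Y_a$ smooth. It is finite by Step 5.

Non-generic values do not change this infimum. Indeed, if $Y_a$ is smooth at the origin, then $Y_{a+\varepsilon}=\mathbb A^n$ by Proposition 3.4. ∎

## 5. Proof of Theorems A and B

It remains to pass from sequences to a uniform statement. Let $W$, $W^\circ$, $Z$, $\rho$ and $u$ be as in the introduction.

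**Lemma 5.1.** *Assume that each point of $Z$ has a neighbourhood, contained in an affine open set with regular functions $P_1,\dots,P_s$, and a semilinear function $G$, with the following property. For every sequence $w_i\in W^\circ$ in this neighbourhood with $\rho_i=\rho(w_i)\to0$, and for every ultrafilter,*
$$\lim\frac{u(w_i)}{|\log\rho_i|}=G\big(\operatorname{val}P_1(w),\dots,\operatorname{val}P_s(w)\big)\in\mathbb R.$$
*Then $u$ is piecewise linear along $Z$.*

*Proof.* Cover $Z$ by finitely many such neighbourhoods. Choose a log resolution on which the ideal of $Z$ and all the nonzero $P_j$ are monomial, and work in a small chart over a point of $Z$.

Put $x=(-\log|s_1|,\dots,-\log|s_k|)$. Then $|\log\rho|=\ell(x)+O(1)$, where $\ell$ is a linear form with non-negative integer coefficients. Each $-\log|P_j|$ has the same form. The set
$$Q=\{x\in[0,\infty]^k:\ell(x)=1\}$$
is compact, with the convention $0\cdot\infty=0$. By assumption, there is a finite semilinear function $G'$ on $Q$ such that
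$$\ell(x_i)\to\infty,\quad\frac{x_i}{\ell(x_i)}\to x\quad\Longrightarrow\quad\frac{u(w_i)}{\ell(x_i)}\to G'(x).\tag{5.1}$$
These are ordinary limits, since the ultrafilter is arbitrary.

Every point of $Q$ is attained by some sequence as in (5.1). A diagonal argument then shows that $G'$ is continuous on $Q$, hence bounded.

Set $\Phi(x)=\ell(x)\,G'(x/\ell(x))$, and $\Phi=0$ where $\ell=0$. This function is continuous, homogeneous and semilinear, so it is piecewise linear. By (5.1), the continuity of $G'$ and the compactness of $Q$, the quotient $(u-\Phi(x))/\ell(x)$ tends to $0$ along every sequence with $\rho\to0$. ∎

*Proof of Theorems A and B.* We apply Lemma 5.1 to the functions $-\log d$, $-\log r_\omega$ and $-\log(|v|_\omega/|v|_{\omega_X})$. For the last one, we use charts in which one coordinate of $v$ equals 1 and the others are bounded.

Theorem 4.1 identifies the three limits with $\mathsf d$, $\mathsf r$ and $\mathsf n$, and Proposition 3.6 puts these in the required form. They are finite. For $\mathsf d$ this follows from $\omega\ge c\,\omega_X$, for $\mathsf n$ from (1.2), and for $\mathsf r$ from Theorem 4.1.

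By Proposition 3.5, the three invariants depend only on $U$. So a model for one Kähler–Einstein current is a model for any other. ∎

**Corollary 5.2.** *The numbers*
$$\liminf_{|y-z|\to0}\frac{\log d(y,z)}{\log|y-z|},\qquad\limsup_{\delta\to0}\frac{\log\operatorname{tr}_{\omega_X}\omega}{|\log\delta|},\qquad\limsup_{\delta\to0}\frac{\log r_\omega}{\log\delta}$$
*are algebraic and independent of $\omega$. Here $|y-z|$ is the distance in the ambient projective space.*

*Proof.* Up to a rational factor, each is an extreme value of finitely many functions $G'$ on the sets $Q$. These functions are continuous and semilinear with algebraic coefficients. ∎

## 6. Toroidal singularities

We prove Theorem C by writing down the semistable path. We may shrink $U$ to be as in Setup 1.1. The formula does not depend, up to constants, on the choice of the $m_l$. So we may assume that $m_1,\dots,m_l$ is a basis of $\tau_{l+1}^\perp\cap M$ for each $l$. Write $\xi_l=\xi_{\tau_l}$.

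Take a sequence $y$ as in the theorem, and put $\rho=e^{-|u|}$. Then $\operatorname{val}\delta(y)<\infty$. Replace $u$ and the $c_l$ by the limits of $u/|u|$ and $c_l/|u|$. Thus $c_l\ge0$ and $\operatorname{val}\chi^m(y)=\langle m,u\rangle$. Put $a_0=0$, $a_l=c_1+\dots+c_l$ and $a_{n+1}=\infty$. By Theorem 4.1, it suffices to prove that
$$\mathsf n(y,v)=\min_l\big(a_l+\operatorname{val}d\log\chi^{m_l}(v)\big).\tag{6.1}$$

**The path on $U_\sigma$.** Let $e_m=\chi^m/\chi^m(y)$, and let $\mathcal G$ be a finite set of nonzero generators of the monoid $\sigma^\vee\cap M$. For $a\in[a_{l-1},a_l]$ with $l\le n$, put
$$u(a)=(a_l-a)\,\xi_l+\sum_{j>l}c_j\xi_j.$$
For $m\in\mathcal G$, let $j(m)$ be the index with $m\in\tau_{j(m)+1}^\perp\setminus\tau_{j(m)}^\perp$. Give the function $e_m-1$ the weight
$$\alpha_m(a)=\begin{cases}-\langle m,u(a)\rangle&\text{if }a\le a_{j(m)},\\ a-a_{j(m)}&\text{if }a\ge a_{j(m)}.\end{cases}$$
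These weights are continuous in $a$, with positive slopes. The algebras $\mathcal A'_a$ they define satisfy $\mathcal A'_0=K^\circ[U_\sigma]$.

Let $a_{l-1}<a<a_l$. For $m\in\mathcal G\cap\tau_l^\perp$, the element $e_m\in\mathcal A'_a$ reduces to 1. Inverting these elements does not change the special fibre. They generate the group of characters in $\tau_l^\perp$, and
$$\tau_l^\vee\cap M=(\sigma^\vee\cap M)+(\tau_l^\perp\cap M).$$
So the localized algebra is generated by
$$z_j=t^{-(a-a_j)}(e_{m_j}-1)\quad(j<l),\qquad t^{\langle m,u(a)\rangle}e_m\quad(m\in\tau_l^\vee\cap M),$$
where we read $u(a)=0$ if $l=n+1$.

Its special fibre is the product of $\mathbb A^{l-1}$ and the toric singularity of $\tau_l$, with Reeb vector $(1,\dots,1,\xi_l)$. This vector has log discrepancy $n$ and minimizes the volume among such toric valuations. By uniqueness, the minimizer of a toric singularity is torus invariant, hence toric. So the special fibre is a semistable cone.

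**The path on $U$.** Choose $\varepsilon>0$ such that all the slopes above are at least $2\varepsilon$. Let $x_1,\dots,x_N$ be the coordinates of $U$. Let $\mathcal A_a$ be generated over $\mathcal A'_a$ by the elements $\zeta_i=t^{-\varepsilon a}(x_i-x_i(y))$. Then $\mathcal A_0=K^\circ[U]$.

For $m\in\mathcal G$ we have $\chi^m-\chi^m(y)\in t^{2\varepsilon a}\mathcal A'_a$. Expand at $y$ the equations of $U$ in $U_\sigma\times\mathbb A^N$, and divide them by $t^{\varepsilon a}$. For $a>0$ they reduce to a linear system in the $\zeta_i$, which has rank $N$ because $\phi$ is étale. So the $\zeta_i$ reduce to 0.

The special fibre of $\mathcal A_a$ is therefore a closed subscheme of that of $\mathcal A'_a$. It contains the origin, so it has dimension $n$, and the two coincide. Hence $(\mathcal A_a)$ is the semistable path at $y$.

For $a>a_n$, the differentials at $y$ of its generators span the same $K^\circ$-module as $dz_1,\dots,dz_n$. Since $dz_l=t^{-(a-a_l)}\,d\log\chi^{m_l}$ at $y$, this proves (6.1), and Theorem C. ∎

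## References

[And90] M. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[BBEGZ19] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Kähler–Einstein metrics and the Kähler–Ricci flow on log Fano varieties*, J. reine angew. Math. 751 (2019).

[BGR84] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean analysis*, Springer, 1984.

[BL21] H. Blum, Y. Liu, *The normalized volume of a singularity is lower semicontinuous*, J. Eur. Math. Soc. 23 (2021).

[BNS22] E. Bruè, A. Naber, D. Semola, *Boundary regularity and stability for spaces with Ricci bounded below*, Invent. Math. 228 (2022).

[CCHSTT] Y. Chen, S.-K. Chiu, M. Hallgren, G. Székelyhidi, T. D. Tô, F. Tong, *On Kähler–Einstein currents*, arXiv:2502.09825.

[CS23] S.-K. Chiu, G. Székelyhidi, *Higher regularity for singular Kähler–Einstein metrics*, Duke Math. J. 172 (2023).

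[dBS23] M. de Borbon, C. Spotti, *Some models for bubbling of (log) Kähler–Einstein metrics*, arXiv:2309.03705.

[Dem82] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. ENS 15 (1982).

[DG16] G. De Philippis, N. Gigli, *From volume cone to metric cone in the nonsmooth setting*, Geom. Funct. Anal. 26 (2016).

[DG18] G. De Philippis, N. Gigli, *Non-collapsed spaces with Ricci curvature bounded from below*, J. Éc. polytech. Math. 5 (2018).

[DS17] S. Donaldson, S. Sun, *Gromov–Hausdorff limits of Kähler manifolds and algebraic geometry, II*, J. Differential Geom. 107 (2017).

[EGZ09] P. Eyssidieux, V. Guedj, A. Zeriahi, *Singular Kähler–Einstein metrics*, J. Amer. Math. Soc. 22 (2009).

[GGZ23] V. Guedj, H. Guenancia, A. Zeriahi, *Strict positivity of Kähler–Einstein currents*, arXiv:2305.12422.

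[GSS26] B. Guo, J. Song, J. Sturm, *Ricci entropy, RCD structures and Kähler spaces*, arXiv:2609.28986.

[Har77] R. Hartshorne, *Algebraic geometry*, Springer, 1977.

[HHM06] D. Haskell, E. Hrushovski, D. Macpherson, *Definable sets in algebraically closed valued fields: elimination of imaginaries*, J. reine angew. Math. 597 (2006).

[HL16] E. Hrushovski, F. Loeser, *Non-archimedean tame topology and stably dominated types*, Princeton University Press, 2016.

[HS17] H.-J. Hein, S. Sun, *Calabi–Yau manifolds with isolated conical singularities*, Publ. Math. IHÉS 126 (2017).

[Ket15] C. Ketterer, *Obata's rigidity theorem for metric measure spaces*, Anal. Geom. Metr. Spaces 3 (2015).

[KM98] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge University Press, 1998.

[LR75] A. H. Lightstone, A. Robinson, *Nonarchimedean fields and asymptotic expansions*, North-Holland, 1975.

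[LT19] C. Li, G. Tian, *Orbifold regularity of weak Kähler–Einstein metrics*, Contemp. Math. 735 (2019).

[LWX21] C. Li, X. Wang, C. Xu, *Algebraicity of the metric tangent cones and equivariant K-stability*, J. Amer. Math. Soc. 34 (2021).

[LX18] C. Li, C. Xu, *Stability of valuations: higher rational rank*, Peking Math. J. 1 (2018).

[MS15] D. Maclagan, B. Sturmfels, *Introduction to tropical geometry*, AMS, 2015.

[MSY06] D. Martelli, J. Sparks, S.-T. Yau, *The geometric dual of $a$-maximisation for toric Sasaki–Einstein manifolds*, Comm. Math. Phys. 268 (2006).

[Oda24] Y. Odaka, *Algebraic geometry of bubbling Kähler metrics*, arXiv:2406.14518.

[Sun23] S. Sun, *Bubbling of Kähler–Einstein metrics*, arXiv:2303.11309.

[Sz24] G. Székelyhidi, *Singular Kähler–Einstein metrics and RCD spaces*, arXiv:2408.10747.

[Xu20] C. Xu, *A minimizing valuation is quasi-monomial*, Ann. of Math. 191 (2020).

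[XZ21] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. 9 (2021).

[XZ24] C. Xu, Z. Zhuang, *Boundedness of log Fano cone singularities and discreteness of local volumes*, arXiv:2404.17134.
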